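\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\heading}[1]{\stepcounter{section}\bigskip
\begin{center}\textsc{\thesection.\ \ #1}\end{center}}
\begin{document}

\begin{center}
\begin{Large}
\textit{Optimal Regularity for the Local Isometric Embedding of Surfaces with Nonnegative Curvature}
\end{Large}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}
\textsc{Abstract.} For each real $r\geq2$ we show that a $C^{r+2}$ metric of nonnegative Gaussian curvature has a local $C^r$ isometric embedding in $\R^3$, and that $r+2$ cannot be replaced by any smaller number. In particular $C^4$ regularity guarantees a local $C^2$ embedding, while $C^{3,\alpha}$ regularity for all $\alpha<1$ does not.
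\end{quote}

\heading{Introduction}

Let $g$ be a Riemannian metric near the origin of $\R^2$, with Gaussian curvature $K$. A local isometric embedding is a map $X$ into $\R^3$ which solves
\begin{equation}
\langle\partial_iX,\partial_jX\rangle=g_{ij}
\end{equation}
in some small neighborhood of the origin. If $g$ and $X$ are $C^2$, then after a rigid motion we can write $X=(Z,u\circ Z)$, where $Z$ is a local diffeomorphism of the plane, and the Gauss equation becomes
\begin{equation}\label{gauss}
\det D^2u=(K\circ Z^{-1})(1+|\nabla u|^2)^2.
\end{equation}
(Its validity for $C^2$ maps is classical; see for instance the proof of \cite[Lemma 2.2]{LW}.) When $K\geq0$ this equation is degenerate elliptic. Sufficiently smooth metrics of this kind have local $C^2$ embeddings, and some rough ones do not. The problem is to find how many derivatives of $g$ are needed for a $C^2$ embedding, or more generally for a $C^r$ embedding. We solve it here for every $r\geq2$. Throughout, if $r=k+\alpha$ with $k$ an integer and $0\leq\alpha<1$, then $C^r$ means $C^{k,\alpha}$ when $\alpha>0$ and the usual class $C^k$ when $\alpha=0$.

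Let us review what is known. In 1985, C.-S. Lin \cite{Lin} used Nash-Moser iteration to prove that a $C^s$ metric with $K\geq0$ has a local $C^{s-6}$ embedding, for integers $s\geq10$. In the other direction, Pogorelov \cite{Po} had found in 1971 a $C^{2,1}$ metric with no local $C^2$ embedding. Its curvature changes sign, and Nadirashvili and Yuan \cite{NY2} later produced a $C^{2,1}$ example with $K\geq0$. To our knowledge the bounds $C^{2,1}$ and $C^{10}$ have not been improved. For the global problem, Guan and Li \cite{GL} and Hong and Zuily \cite{HZ} showed that a $C^4$ metric on the sphere with $K\geq0$ has a $C^{1,1}$ embedding. More regularity has been obtained under additional hypotheses on the embedding \cite{J} or on the zeros of $K$ \cite{LS}, but Jiang and Shi \cite{JS} have recently shown that the global embedding may fail to be $C^2$ even when the metric is $C^\infty$. Finally, if $K$ is allowed to take negative values then no amount of smoothness suffices for the local problem. Smooth counterexamples were proposed by Nadirashvili and Yuan \cite{NY1}; a smooth metric with no smooth local embedding is given in \cite{OA}, and one with no $C^2$ local embedding by Luo and Wang \cite{LW}. Our result is the following.

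\begin{theorem}\label{main}
Let $r\geq2$ be a real number.

\emph{(i)} If $g$ is a $C^{r+2}$ metric with $K\geq0$ near the origin, then some neighborhood of the origin has a $C^r$ isometric embedding in $\R^3$, whose image lies on a convex graph.

\emph{(ii)} There is a metric on the unit disc with $K\geq0$, of class $C^s$ for every $s<r+2$, such that no neighborhood of the origin has a $C^r$ isometric immersion in $\R^3$.
\end{theorem}

Thus all $C^s$ metrics with $K\geq0$ have local $C^r$ embeddings if and only if $s\geq r+2$. No condition is placed on the zero set of $K$. The neighborhood obtained in (i) depends on $r$. The Lipschitz classes are not part of the scale $C^s$, and we do not decide whether, for example, $C^{3,1}$ is enough when $r=2$. The proof also settles the corresponding question for graphs of prescribed curvature.

\begin{theorem}\label{graph}
Let $r\geq2$. If $K\in C^r$ is nonnegative, then
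\begin{equation}\label{pres}
\det D^2u=K(x,y)(1+|\nabla u|^2)^2
\end{equation}
has a convex $C^r$ solution near the origin. There is a nonnegative $K$, of class $C^s$ for every $s<r$, for which \eqref{pres} has no $C^r$ solution near the origin.
\end{theorem}

Both halves of the proof use the partial Legendre transform, which was applied to the regularity of degenerate equations by Guan \cite{G} and by Sawyer and Wheeden \cite{SW}. For existence, we combine it with the two-point maximum principle of Ishii and Lions \cite{IL} to solve \eqref{pres} with $u$ exactly as regular as $K$. The unknown map $Z$ in \eqref{gauss} can then be found from Schauder's fixed point theorem, and no Nash-Moser iteration is needed. It is known from the Dirichlet problem that two derivatives of $K$ are critical for bounds on $D^2u$; see Wang \cite{W} and Guan, Trudinger, and Wang \cite{GTW}. The examples there concern one particular solution, whereas in (ii) every local solution must be excluded.

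We end this introduction by laying out the counterexample and reducing (ii) to a statement about the second fundamental form $II$. The plan of forcing $II$ to vanish on closed curves is due to Nadirashvili and Yuan \cite{NY1}, and the concluding integration by parts is as in Khuri \cite{Kh}. Let $z$ be a complex coordinate on the unit disc $B_1$, and let $\mathcal{C}_i=\{|z|=1/i\}$, $i\geq2$. Choose pairwise disjoint closed discs $D_j\subset B_1$, which miss these circles and have radii tending to zero, so that each point of each $\mathcal{C}_i$ is the limit of a subsequence of the $D_j$. This can be done one disc at a time, since the circles together with the origin form a closed nowhere dense set. The metric will have the form
\begin{equation}\label{metric}
g=e^{2\varphi}|dz|^2,\qquad-\Delta\varphi=\sum_jf_j,
\end{equation}
where $f_j\geq0$ is smooth, not identically zero, and supported in the interior of $D_j$. Hence $K\geq0$, and $K=0$ on every $\mathcal{C}_i$. We shall choose the $f_j$ so that every $C^r$ isometric immersion $X$ of an open subset of $B_1$ satisfies
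\begin{equation}\label{vanish}
II(P)=0\quad\text{for all $P\in\textstyle\bigcup_i\mathcal{C}_i$ in the domain of $X$.}
\end{equation}
Grant this, and suppose that $X=(Z,u\circ Z)$ is defined near the origin. Let $\Omega=Z(\{|z|<1/i\})$ with $i$ large. Then $D^2u=0$ on $\partial\Omega$, so $\nabla u$ is constant there. As $\{|z|<1/i\}$ contains some of the discs $D_j$, equation \eqref{gauss} and Stokes' formula (valid for $u\in C^2$ by approximation) give the contradiction
\begin{equation}\label{stokes}
0<\int_\Omega\det D^2u=\int_{\partial\Omega}u_x\,du_y=0.
\end{equation}

In \S1 we solve the prescribed curvature equation with estimates that are independent of $\min K$. In \S2 we deduce the existence statements of both theorems. In \S3 we define the functions $f_j$ and prove \eqref{vanish}.

\heading{An Estimate Without Loss of Derivatives}

Fix an integer $k\geq2$. In order to treat $C^k$ and $C^{k,\alpha}$ together, we use a modulus of continuity $\omega=\omega_0^\beta$, where $0<\beta<1$ and $\omega_0\in C^0[0,\infty)\cap C^2(0,\infty)$ is concave and increasing, with $\omega_0(0)=0$ and $\omega_0(1)=1$. Then
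\begin{equation}\label{omega}
\omega(\lambda t)\leq\lambda^\beta\omega(t)\ \ (\lambda\geq1),\qquad0\leq t\omega'\leq\omega,\qquad\omega''\leq-\frac{1-\beta}{\beta}\,\frac{(\omega')^2}{\omega}.
\end{equation}
In particular $\omega(t)\geq t^\beta\geq t$ for $t\leq1$. On a convex set, let $C^{j,\omega}$ have the norm
\[
\|f\|_{j,\omega}=\sum_{|\gamma|\leq j}\sup|\partial^\gamma f|+\sum_{|\gamma|=j}\ \sup_{0<|a-b|\leq1}\frac{|\partial^\gamma f(a)-\partial^\gamma f(b)|}{\omega(|a-b|)}.
\]
By \eqref{omega}, products, compositions, and inverse maps obey the same bounds in these norms as in H\"older norms. In this section and the next, $C$ denotes constants depending only on $k$ and $\beta$.

Let $S=\R\times[-1,1]$, with coordinates $(p,y)$. The word periodic will always mean $2\pi$-periodic in the first variable. Fix a smooth periodic function $\eta(p)\geq0$ which equals $p^2$ for $|p|\leq2$. Given $\tau\in[0,1]$ and a positive periodic $K\in C^\infty(\R^2)$, we consider the problem
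\begin{equation}\label{bvp}
\begin{gathered}
v_{yy}+K(v_p,y)N^2v_{pp}=0\ \text{ in }S,\qquad N=1+\tau(\eta(p)+v_y^2),\\
V:=v-\tfrac12p^2\ \text{ is periodic and vanishes on }\partial S.
\end{gathered}
\end{equation}
For $\tau=1$ and $|p|\leq2$ this is the partial Legendre transform of \eqref{pres}. The maximum principle will only control derivatives in $p$, so we begin with an interpolation lemma of Landau-Marchaud type.

\begin{lemma}\label{interp}
Let $f\in C^\infty(S)$ be periodic. Suppose that $|f|,|f_p|,|f_{yy}|\leq1$ and $|f_p(p,y)-f_p(p',y)|\leq\omega(|p-p'|)$. Then $\|f\|_{1,\omega}\leq C$.
\end{lemma}

\begin{proof}
For $\phi\in C^2[-1,1]$ and $0<h\leq1$, Taylor's formula gives
\[
\sup|\phi'|\leq2h^{-1}\sup|\phi|+h\sup|\phi''|.
\]
Thus $|f_y|\leq3$. Write $\Delta_hf=f(p+h,y)-f(p,y)$. Since $|\Delta_h^2f|\leq h\omega(h)$ and $|\Delta_h^2f_{yy}|\leq4$, the same inequality yields $|\Delta_h^2f_y|\leq6\omega(h)$ for $h\leq1$. For $h\geq1$ we have $|\Delta_h^2f_y|\leq12\leq12\omega(h)$. The number $M=\sup_{h>0}\sup_S|\Delta_hf_y|/\omega(h)$ is finite because $f$ is smooth. From $2\Delta_h=\Delta_{2h}-\Delta_h^2$ and \eqref{omega} we get $2M\leq2^\beta M+12$, so $M\leq C$. As $|f_{yy}|\leq1$, the function $f_y$ has modulus $C\omega$ in both variables. Finally $|f_p-h^{-1}\Delta_hf|\leq\omega(h)$, so that with $h=|y-y'|$,
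\[
|f_p(p,y)-f_p(p,y')|\leq2\omega(h)+\sup|\Delta_hf_y|\leq C\omega(h).\qedhere
\]
\end{proof}

\begin{lemma}\label{apriori}
There are $\eps_0>0$ and $C_0$, depending only on $k$ and $\beta$, with the following property. If $\|K\|_{k,\omega}\leq\eps\leq\eps_0$, and $v\in C^\infty(S)$ solves \eqref{bvp} with $\|V\|_{k,\omega}\leq\frac12$, then $\|V\|_{k,\omega}\leq C_0\eps$.
\end{lemma}

\begin{proof}
Put $A=K(v_p,y)N^2$ and $L=\partial_y^2+A\partial_p^2$. Subscripts on $A$ and $N$ denote total derivatives in $(p,y)$, while $K$ and its derivatives are evaluated at $(v_p,y)$. The hypotheses give $N\geq1$, $\|N\|_{k-1,\omega}\leq C$, and $\|A\|_{k-1,\omega}\leq C\eps$. Since $K\geq0$ on $\R^2$, Taylor's formula gives Glaeser's inequality $|\nabla K|^2\leq C\eps K$. Therefore
\begin{equation}\label{gradA}
|\nabla A|\leq C\sqrt{\eps A}.
\end{equation}
In the formula $A_p=K_xv_{pp}N^2+2KNN_p$, the factors $K_x$ and $K$ are bounded by $C\sqrt{\eps A}$ and have Lipschitz constant $C\eps$, and the other factors are bounded in $C^{0,\omega}$. It follows that
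\begin{equation}\label{diffA}
|A_p(p,y)-A_p(p',y)|\leq C\eps|p-p'|+C\sqrt{\eps A(p,y)}\,\omega(|p-p'|).
\end{equation}

\emph{Step 1: the equation for the highest derivative.} Let $\mathcal{R}$ stand for any finite sum of terms $(\partial^\gamma K)Q$ with $|\gamma|\leq k$, where $Q$ is a fixed smooth function of $\tau$, $p$, and the derivatives of $V$ of order at most $k$, periodic in $p$. Since $(p,y)\mapsto(v_p,y)$ is uniformly Lipschitz, we have $\|\mathcal{R}\|_{0,\omega}\leq C\eps$. Set $w=\partial_p^kV$. The chain rule gives
\[
\partial_p^kA=K_xN^2w_p+4\tau KNv_yw_y+\mathcal{R},
\]
and applying $\partial_p^k$ to the equation gives
\[
Lw+kA_pw_p+v_{pp}\,\partial_p^kA=\mathcal{R}.
\]
Now $K_xN^2v_{pp}=A_p-2AN_p/N$, and $N_y=2\tau v_yv_{yy}=-2\tau KN^2v_yv_{pp}$. Hence
\[
Lw-\frac2N(N_yw_y+AN_pw_p)+(k+1)A_pw_p=\mathcal{R}.
\]
The term containing $w_y$ is removed by the substitution $w=NW$, which leads to
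\[
N\big(LW+(k+1)A_pW_p\big)+W\Big[LN-\frac2N(N_y^2+AN_p^2)+(k+1)A_pN_p\Big]=\mathcal{R}.
\]
Because $v_{yy}=-Av_{pp}$ and $Lv_y=-A_yv_{pp}$, we have
\[
LN=\tau\big(A\eta''-2A_yv_yv_{pp}-2Av_{pp}v_{yy}+2Av_{py}^2\big).
\]
No third derivatives of $v$ remain, and the whole bracket is of the form $\mathcal{R}$. We conclude that
\begin{equation}\label{Weq}
LW+(k+1)A_pW_p=F,\qquad\|F\|_{0,\omega}\leq C\eps,\qquad W|_{\partial S}=0.
\end{equation}
As $W$ is periodic, comparison with multiples of $1-y^2$ shows that $|W|\leq C\eps$.

\emph{Step 2: continuity in $p$.} Let
\[
M=\sup_{p\neq p',\ |y|\leq1}\frac{W(p,y)-W(p',y)}{(2-y^2)\,\omega(|p-p'|)}.
\]
We claim that $M\leq C\eps$, and may assume $M>0$. Since $W$ is smooth and periodic, and $t/\omega(t)\to0$ as $t\to0$, the supremum is attained at a point with $0<t:=|p-p'|\leq\pi$. Moreover $|y|<1$ by the boundary condition. Put $m=M(2-y^2)$, and evaluate $\omega$ and its derivatives at $t$. The first and second derivative tests in the separate variables $p,p',y$ give
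\begin{gather*}
W_p(p,y)=W_p(p',y)=\pm m\omega',\qquad W_{yy}(p,y)-W_{yy}(p',y)\leq-2M\omega,\\
W_{pp}(p,y)\leq m\omega'',\qquad-W_{pp}(p',y)\leq m\omega''\leq0.
\end{gather*}
Subtract \eqref{Weq} at the two points and use \eqref{diffA}. With $A=A(p,y)$ we find
\[
-C\eps\omega\leq-2M\omega+m\big[A\omega''+C\eps t\omega'+C\sqrt{\eps A}\,\omega\omega'\big].
\]
By Young's inequality the last term in the bracket is at most $\frac{1-\beta}{\beta}A(\omega')^2/\omega+C\eps\omega^3$. In view of \eqref{omega} and $\omega(t)\leq\pi$, the bracket is therefore at most $C\eps\omega$. Thus $2M\leq C\eps+C\eps M$, which proves the claim if $\eps_0$ is small.

\emph{Step 3: a weighted gradient bound.} Fix $(p_0,y_0)\in S$ and let $a=A(p_0,y_0)$, so that $0<a\leq C\eps$. Introduce coordinates $(\bar p,\bar y)$ by $p=p_0+a\bar p$, $y=y_0+\sqrt a\,\bar y$. Then \eqref{Weq} becomes
\[
W_{\bar y\bar y}+(A/a)W_{\bar p\bar p}+(k+1)A_pW_{\bar p}=aF.
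\]
By \eqref{gradA}, the function $\sqrt{A/a}$ has Lipschitz constant $C\sqrt\eps$ in the new coordinates, and it equals $1$ at their origin. For small $\eps_0$ the equation is thus uniformly elliptic, with uniformly Lipschitz leading coefficients and bounded drift, on the part of $S$ where $|\bar p|,|\bar y|\leq2$. This set meets at most one of the boundary lines, and $W=0$ on that line. The interior and boundary $W^{2,3}$ estimates \cite[Theorems 9.11 and 9.13]{GT} and Sobolev's inequality give $|W_{\bar p}(0,0)|\leq C(\sup|W|+\sup|aF|)$. In other words,
\begin{equation}\label{weighted}
A|W_p|\leq C\eps\quad\text{in }S.
\end{equation}

\emph{Step 4: the other derivatives.} Let $f=\partial_p^{k-1}V$. By Steps 1 and 2, $f_p=NW$ is bounded by $C\eps$ and has modulus $C\eps\omega$ in $p$. Since $f$ has mean zero in $p$, also $|f|\leq C\eps$. Furthermore
\[
f_{yy}=-\partial_p^{k-1}(Av_{pp})=-Aw_p+\mathcal{R},
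\]
which is bounded by $C\eps$ according to \eqref{weighted}. Lemma \ref{interp} now gives $\|f\|_{1,\omega}\leq C\eps$. This controls $\partial_p^kV$ and $\partial_p^{k-1}V_y$ in $C^{0,\omega}$. By integration it also bounds $\partial_p^jV$ and $\partial_p^jV_y$ for $1\leq j\leq k-1$, as these have mean zero in $p$. Lastly, $V_{yy}=-Av_{pp}$ gives $\|V_{yy}\|_{k-2,\omega}\leq C\eps$, and with the boundary condition this bounds $V$ and $V_y$. All derivatives of order at most $k$ are now accounted for.
\end{proof}

From now on we assume, as we may, that $C_0\geq3$ and $C_0\eps_0\leq\frac14$.

\begin{proposition}\label{solve}
Let $K\in C^\infty(\R^2)$ be positive and periodic, with $\eps:=\|K\|_{k,\omega}\leq\eps_0$. Then problem \eqref{bvp} with $\tau=1$ has a unique smooth solution $v$. Its partial Legendre transform $u$ is a smooth convex solution of \eqref{pres} on $[-1,1]^2$, with $\|u\|_{k,\omega}\leq C$ and $|\nabla u(0)|\leq C\eps$.
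\end{proposition}

\begin{proof}
Consider \eqref{bvp} with $K$ replaced by $K_\tau=\tau K+(1-\tau)\eps$. These functions have norm at most $\eps$, and they have a common positive lower bound on $S$. Let $J$ be the set of $\tau\in[0,1]$ for which there is a smooth solution with $\|V\|_{k,\omega}\leq C_0\eps$. Then $0\in J$, with $V=\frac\eps2(1-y^2)$.

The linearized operator is uniformly elliptic and has no zeroth order term, so its periodic Dirichlet problem is uniquely solvable. If $\tau\in J$, the implicit function theorem in $C^{k+1,1/2}$ and elliptic regularity give smooth solutions with $\|V\|_{k,\omega}\leq\frac12$ for nearby parameters. These parameters lie in $J$ by Lemma \ref{apriori}, so $J$ is open. For $\tau\in J$ the coefficient $A$ is bounded in $C^1$ and bounded away from zero. Repeated use of the Schauder estimates then bounds $V$ in every $C^m$, in terms of $\min_SK$ and higher norms of $K$. Hence $J$ is closed, and $1\in J$. The difference of two solutions satisfies a linear elliptic equation with bounded coefficients and no zeroth order term, so it vanishes by the maximum principle.

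Since $v_{pp}\geq\frac34$, we may use $x=v_p(p,y)$ and $y$ as coordinates and define $u(x,y)=xp-v(p,y)$. Then
\begin{equation}\label{legendre}
u_x=p,\qquad u_y=-v_y,\qquad u_{xx}=\frac1{v_{pp}},\qquad\det D^2u=-\frac{v_{yy}}{v_{pp}}.
\end{equation}
If $|x|\leq1$ then $|p|\leq2$, so $N=1+|\nabla u|^2$ and $u$ is a convex solution of \eqref{pres}. The inverse map $(x,y)\mapsto(p,y)$ is bounded in $C^{k-1,\omega}$, and the stated estimates follow from the first two identities in \eqref{legendre}.
\end{proof}

\heading{Construction of the Embedding}

A metric is determined by its curvature, regarded as a function of geodesic parallel coordinates. We first show that passing to such coordinates on the graph of $u$ costs no derivatives.

Let $K$ and $u$ be as in Proposition \ref{solve}, and let $\nu$ be the upward unit normal of the graph. Define a map $Y(t_1,t_2)$ into the graph as follows. At $Y(0)=(0,0,u(0))$, let $\partial_1Y$ be the unit vector along $(1,0,u_x(0))$, and let $\partial_2Y=\nu\times\partial_1Y$. Let $t_2\mapsto Y(0,t_2)$ be a geodesic, and let $t_1\mapsto Y(t_1,t_2)$ be the unit speed geodesics orthogonal to it. For $|t_1|,|t_2|\leq\frac14$ all these curves remain over $[-\frac12,\frac12]^2$, so $Y$ is defined and smooth there. Write $Y=(Z,u\circ Z)$ and $e=\partial_1Y$, and regard $\nu$ as a function of $(t_1,t_2)$. By the Gauss lemma and the Jacobi equation, $\partial_2Y=G\,\nu\times e$, where
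\begin{equation}\label{jacobi}
\partial_1^2G+(K\circ Z)G=0,\qquad G(0,t_2)=1,\qquad\partial_1G(0,t_2)=0.
\end{equation}
The induced metric is $dt_1^2+G^2dt_2^2$. Splitting $de$ into tangential and normal parts gives
\begin{equation}\label{frame}
de=(\partial_1G)(\nu\times e)\,dt_2-\langle e,d\nu\rangle\,\nu.
\end{equation}

\begin{lemma}\label{fermi}
If $\eps_0$ is small enough, there is $\rho\in(0,\frac1{16})$, depending only on $k$ and $\beta$, such that $\|Y\|_{k,\omega}\leq C$ and $|DZ-I|\leq\frac14$ on $B_{4\rho}$. Moreover $Z(B_{\rho/2})\subset B_\rho$, and $Z|_{B_{4\rho}}$ has an inverse $\Psi$ on $B_{3\rho}$ with $\|\Psi\|_{k,\omega}\leq C$.
\end{lemma}

\begin{proof}
By \eqref{jacobi}, $G$ and $\partial_1G$ are bounded, so $Y$ is bounded in $C^1$. Then $K\circ Z$ is bounded in $C^1$, and so is $\nu$, which is a smooth function of $(\nabla u)\circ Z$. It follows from \eqref{jacobi} and \eqref{frame} that $G$ and $e$ are bounded in $C^1$. Thus $Y$ is bounded in $C^2$, and therefore in $C^{1,\omega}$.

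Suppose that $Y$ is bounded in $C^{j,\omega}$, where $1\leq j\leq k-1$. Then $K\circ Z$ and $\nu$ are bounded in $C^{j,\omega}$. So are $G$ and $\partial_1G$. Indeed, their derivatives in $t_2$ and the differences of these derivatives are estimated by Gronwall's inequality, and derivatives involving $t_1$ are then read off from \eqref{jacobi}. The right side of \eqref{frame} is now bounded in $C^{j-1,\omega}$. Hence $\partial_1Y=e$ and $\partial_2Y=G\,\nu\times e$ are bounded in $C^{j,\omega}$, and $Y$ is bounded in $C^{j+1,\omega}$. By induction $\|Y\|_{k,\omega}\leq C$.

Finally $Z(0)=0$, $|DZ(0)-I|\leq C\eps_0$, and $|D^2Z|\leq C$. This gives the bound on $DZ-I$ for small $\eps_0$ and $\rho$. The remaining statements follow from the inverse function theorem and the identity $D\Psi=(DZ)^{-1}\circ\Psi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}\,\textup{(i)}]
Write $r=k+\alpha$ with $0\leq\alpha<1$. The Christoffel symbols of $g$ are $C^{k+1}$, so geodesic parallel coordinates based on a geodesic through the origin form a $C^{k+1}$ chart. It is enough to find a $C^r$ embedding in this chart. There the curvature is a $C^r$ function $\kappa(t_1,t_2)\geq0$, and $g=dt_1^2+G_*^2dt_2^2$, where $G_*$ solves \eqref{jacobi} with $\kappa$ in place of $K\circ Z$.

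If $\alpha>0$, take $\omega_0(t)=t$ and $\beta=\alpha$. If $\alpha=0$, let $m(t)\geq t$ be a concave increasing modulus of continuity for $D^k\kappa$ on a small closed disc. Take $\beta=\frac12$ and $\omega_0(t)=\int m(\theta t)\phi(\theta)\,d\theta$, where $0\leq\phi\in C_c^\infty(1,2)$ is normalized so that $\omega_0(1)=1$. In both cases $\kappa\in C^{k,\omega}$ near the origin, and $C^{k,\omega}\subset C^r$. Replacing $g$ by $\lambda^{-2}g$ replaces $\kappa$ by $\lambda^2\kappa(\lambda t_1,\lambda t_2)$. We may therefore assume that $\kappa$ is defined on $B_1$ and that $\|\kappa\|_{k,\omega}$ is as small as we like.

Let $\mathcal{K}$ be the set of nonnegative functions $H$ on $\R^2$ which are supported in $\overline B_{2\rho}$ and satisfy $\|H\|_{k,\omega}\leq\eps_0/2$. This set is convex, and it is compact in the uniform norm. Fix $0<\delta<\min(\rho,\eps_0/2)$. For $H\in\mathcal{K}$, form $H^\delta$ by mollifying $H$ at scale $\delta$ with a nonnegative kernel, extending periodically, and adding the constant $\delta$. Then
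\begin{equation}\label{mollify}
H^\delta\geq\delta,\qquad\|H^\delta\|_{k,\omega}\leq\eps_0,\qquad|H^\delta-H|\leq2\delta\ \text{ on }B_1.
\end{equation}
Apply Proposition \ref{solve} and Lemma \ref{fermi} to $H^\delta$, obtaining $u,Y,Z,\Psi$. Fix a nonnegative $\chi\in C_c^\infty(B_{2\rho})$ equal to $1$ on $B_\rho$, and define
\[
T_\delta H=\chi\cdot(\kappa\circ\Psi).
\]
By Lemma \ref{fermi}, $\|T_\delta H\|_{k,\omega}\leq C\|\kappa\|_{k,\omega}$ with $C$ independent of $\delta$. We choose the scale $\lambda$ once and for all so that the right side is at most $\eps_0/2$. Then $T_\delta$ maps $\mathcal{K}$ into itself.

The map $T_\delta$ is continuous. Indeed, for fixed $\delta$ the functions $H^\delta$ are bounded in every $C^m$ and bounded below by $\delta$. As in the proof of Proposition \ref{solve}, the corresponding functions $V$ are bounded in every $C^m$. By uniqueness, uniform convergence of $H$ implies smooth convergence of $V$, and hence convergence of $u$, $Y$, and $\Psi$.

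Schauder's theorem now provides $H_\delta\in\mathcal{K}$ with $T_\delta H_\delta=H_\delta$. Denote the associated objects by $u_\delta,Y_\delta,Z_\delta,G_\delta$. Since $Z_\delta(B_{\rho/2})\subset B_\rho$, the fixed point equation gives $H_\delta\circ Z_\delta=\kappa$ on $B_{\rho/2}$. By \eqref{mollify}, the coefficient in the equation \eqref{jacobi} for $G_\delta$ differs from $\kappa$ by at most $2\delta$ on this disc. Therefore $G_\delta\to G_*$ uniformly on $B_{\rho/2}$ as $\delta\to0$. The maps $Y_\delta$ and $u_\delta$ are bounded in $C^{k,\omega}$, so along a subsequence they converge in $C^k$ to limits $Y=(Z,u\circ Z)$ and $u$ of class $C^{k,\omega}$. The function $u$ is convex, and $Y$ induces the metric $dt_1^2+G_*^2dt_2^2=g$ on $B_{\rho/2}$. It is an embedding because $|DZ-I|\leq\frac14$.
\end{proof}

The existence statement of Theorem \ref{graph} needs no fixed point. Choose $\omega$ for $K$ as above, and put $H(x,y)=\lambda^2\chi(x,y)K(\lambda x,\lambda y)$, which lies in $\mathcal{K}$ for small $\lambda$. Apply Proposition \ref{solve} to $H^\delta$ and let $\delta\to0$ along a subsequence. If $u$ is the limit, then $\lambda u(x/\lambda,y/\lambda)$ is a convex $C^r$ solution of \eqref{pres} near the origin.

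\heading{Vanishing of the Second Fundamental Form}

We now complete the construction \eqref{metric} and prove \eqref{vanish}. In each disc $D_j$ the curvature will oscillate across a large number of thin radial stripes. A surface with $II(P)\neq0$ is almost ruled near $P$, and whatever the direction of its rulings, one of them must point at the center of the stripes. Along this ruling the oscillations of $K$ are passed on to $u$ with no gain of derivatives.

Fix a nonnegative $\chi\in C_c^\infty(\frac12,\frac72)$ equal to $1$ on $[1,3]$. We define $f_j$ and its potential $\psi_j=-\frac1{2\pi}\log|\cdot|*f_j$ by induction. The function $\varphi_{j-1}=\sum_{i<j}\psi_i$ is harmonic in $D_j$. Hence there is a holomorphic function $\zeta_j$ in $D_j$, vanishing at the center, with $|\zeta_j'|=e^{\varphi_{j-1}}$. Choose $0<\rho_j\leq1/j$ so that $\zeta_j$ maps a neighborhood $U_j$ of the center, relatively compact in the interior of $D_j$, conformally onto $\{|\zeta|<4\rho_j\}$. For an integer $n_j\geq j+2$, put $\eps_j=n_j^{-r}\log n_j$ and
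\begin{equation}\label{fj}
f_j=\eps_j\,|\zeta_j'|^2\,\chi(|\zeta_j|/\rho_j)\big(1+\cos(n_j\arg\zeta_j)\big)\quad\text{in }U_j,
\end{equation}
with $f_j=0$ elsewhere. If $j$ is fixed and $n_j\to\infty$, then $\|f_j\|_{C^s}=O(n_j^{s-r}\log n_j)$ for $s\geq0$. By the standard estimates for potentials, $\psi_j\to0$ in $C^s(\overline B_1)$ for every $s<r+2$, and $\|\psi_j\|_{C^1(\overline B_1)}=O(\eps_j)=o(1/n_j)$. We can therefore choose $n_j$ so large that
\[
\|\psi_j\|_{C^{r+2-1/j}(\overline B_1)}\leq2^{-j},\qquad\sup_{U_i}\big(|\psi_j|+|\nabla_{\zeta_i}\psi_j|\big)\leq\frac{2^{-j}}{n_i}\quad(1\leq i\leq j).
\]
Then $\varphi=\sum\psi_j$ is of class $C^s$ for every $s<r+2$, and \eqref{metric} holds. In the coordinate $\zeta=\zeta_j$ on $U_j$, with $\psi=\sum_{i\geq j}\psi_i$, we have
\begin{equation}\label{local}
\begin{gathered}
g=e^{2\psi}|d\zeta|^2,\qquad|\psi|+|\nabla\psi|\leq1/n_j,\\
K=e^{-2\psi}\eps_j\big(1+\cos(n_j\arg\zeta)\big)\quad\text{for }\rho_j\leq|\zeta|\leq3\rho_j.
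\end{gathered}
\end{equation}

Suppose that \eqref{vanish} fails at $P$ for some $C^r$ isometric immersion $X$. Since $K(P)=0$, after a rigid motion we have $X=(Z,u\circ Z)$ near $P$, where $u\in C^r$ and
\[
Z(P)=0,\qquad\nabla u(0)=0,\qquad D^2u(0)=\operatorname{diag}(\mu,0),\qquad\mu>0.
\]
Near the origin $u_{xx}>0$ and $\det D^2u\geq0$, so $D^2u\geq0$. Let $v$ be the partial Legendre transform of $u/\mu$, that is, $p=u_x/\mu$ and $v(p,y)=xp-u/\mu$. Then $\nabla v=(x,-u_y/\mu)$, so $v$ is of class $C^r$ in a fixed neighborhood of the origin. As in \eqref{legendre},
\begin{equation}\label{veq}
D^2v(0)=\operatorname{diag}(1,0),\qquad v_{yy}=-\mu^{-2}v_{pp}\det D^2u.
\end{equation}

Pass to a subsequence of the discs which converges to $P$, and drop the index $j$ from $U,\zeta,\rho,n,\eps$. In what follows $j$ is large, the symbol $o(\cdot)$ refers to $j\to\infty$ and is uniform on the sets considered, and constants $C$ may depend on $X$ but not on $j$.

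The map $\Phi=\zeta\circ Z^{-1}$ is a $C^2$ isometry from $Z(U)$, with the metric $dx^2+dy^2+du^2$, onto $\{|\zeta|<4\rho\}$ with the metric $e^{2\psi}|d\zeta|^2$. In particular $D\Phi^{T}D\Phi=I+o(1)$. The Christoffel symbols of the first metric are $u_cu_{ab}/(1+|\nabla u|^2)$, and those of the second are $O(1/n)$. Their transformation law and the convexity of $u$ give
\begin{equation}\label{hess}
|D^2\Phi(T,T)|\leq C\,D^2u(T,T)+C|T|^2/n,\qquad T\in\R^2.
\end{equation}
Thus $\Phi^{-1}$ has bounded second derivatives on the disc $\{|\zeta|<4\rho\}$, and its differential lies within $o(1)$ of a constant orthogonal matrix. After rotating or reflecting the coordinate $\zeta$, we may assume that $D\Phi=I+o(1)$. This only replaces $\cos(n\arg\zeta)$ in \eqref{local} by $\cos(n\arg\zeta+\theta_0)$ for some constant $\theta_0$. Let $(x_*,y_*)=\Phi^{-1}(0)$. The domain of $\Phi$ contains the disc of radius $3\rho$ about this point, and there $\Phi(x,y)=(x-x_*,y-y_*)+o(\rho)$.

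Put $y_0=y_*+2\rho$, define $p_*$ by $v_p(p_*,y_0)=x_*$, and let
\[
R=\{(p,y)\mid|p-p_*|\leq\rho,\ |y-y_0|\leq\rho/2\}.
\]
These rectangles shrink to the origin. On $R$ we therefore have
\begin{equation}\label{onR}
v_{pp}=1+o(1),\qquad v_{py}=o(1),\qquad\Phi(v_p,y)=(p-p_*,y-y_*)+o(\rho).
\end{equation}
In particular $\Phi(v_p,y)$ lies in the upper half of the annulus $\rho<|\zeta|<3\rho$, where we take $0<\arg\zeta<\pi$. By \eqref{gauss}, \eqref{local}, and \eqref{veq},
\begin{equation}\label{vyy}
v_{yy}=-\mu^{-2}\eps\big(1+\cos\Theta+o(1)\big),\qquad\Theta(p,y):=n\arg\Phi(v_p,y)+\theta_0.
\end{equation}
Let $c\in(0,1)$ be a constant to be fixed below, and set
\[
h=\frac{2\pi\rho}{n},\qquad\ell=\frac{c\rho}{\sqrt{\log n}},\qquad\mathcal{I}=[y_0-\ell,y_0+\ell].
\]
Both $h$ and $\ell$ are $o(\rho)$, and since $r\geq2$,
\begin{equation}\label{scales}
\eps\ell^2=c^2\rho^2n^{-r}\leq c^2h^2,\qquad\eps\ell\leq h,\qquad\ell/n\leq h.
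\end{equation}
The next lemma finds a segment $\{p_0\}\times\mathcal{I}$ which follows a single stripe.

\begin{lemma}\label{stripe}
There are numbers $p_0=p_*+o(\rho)$ and $\Theta_0$ such that
\[
|\Theta(p_0,y)-\Theta_0|\leq Cc^2+o(1)\qquad\text{for all }y\in\mathcal{I},
\]
where $C$ is independent of $c$.
\end{lemma}

\begin{proof}
The curves $y\mapsto(v_p(p,y),y)$ may only be $C^1$, so we average them. For $|p-p_*|\leq\rho/2$ and $y\in\mathcal{I}$ let
\[
\xi(p,y)=\frac{v(p+h,y)-v(p-h,y)}{2h}.
\]
This function is $C^2$, and $\xi(p,y)=v_p(p',y)$ for some $p'$ with $|p'-p|\leq h$. By \eqref{onR} and \eqref{vyy},
\begin{equation}\label{xi}
\xi=v_p+o(h),\qquad\xi_y=o(1),\qquad|\xi_{yy}|\leq C\eps/h.
\end{equation}
For fixed $p$ consider the curves $\gamma(y)=(\xi(p,y),y)$ and $\sigma=\Phi\circ\gamma$. We have $\sigma(y_0)=(p-p_*,2\rho)+o(\rho)$ and $\sigma'(y_0)=(0,1)+o(1)$, so that
\[
\det\big(\sigma(y_0),\sigma'(y_0)\big)=p-p_*+o(\rho).
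\]
The left side is continuous in $p$, and thus vanishes at some $p_0=p_*+o(\rho)$. From now on take $p=p_0$. The tangent line of $\sigma$ at $y_0$ then passes through $\zeta=0$.

We show that $\sigma$ stays close to this line. At $\gamma(y)$ we have $\nabla u=\mu(p',-v_y(p',y))$ with $|p'-p_0|\leq h$. By \eqref{onR}, \eqref{vyy}, and \eqref{scales}, the vector $b(y)=\nabla u(\gamma(y))-\nabla u(\gamma(y_0))$ satisfies $|b|\leq C(h+\eps\ell)\leq Ch$ on $\mathcal{I}$. Since $(b\cdot\gamma')'=D^2u(\gamma',\gamma')+b\cdot\gamma''$, it follows from \eqref{xi} that
\[
\int_{\mathcal{I}}D^2u(\gamma',\gamma')\,dy\leq Ch+C\eps\ell\leq Ch.
\]
Now $\sigma''=D\Phi\,\gamma''+D^2\Phi(\gamma',\gamma')$, so \eqref{hess} gives
\[
\int_{\mathcal{I}}|\sigma''|\,dy\leq C\big(\eps\ell/h+h+\ell/n\big).
\]
Using \eqref{scales} once more, we obtain for $y\in\mathcal{I}$
\[
|\sigma(y)-\sigma(y_0)-(y-y_0)\sigma'(y_0)|\leq C(\eps\ell^2/h+h\ell)\leq(Cc^2+o(1))h.
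\]
By \eqref{xi}, the same bound holds with $\Phi(v_p(p_0,y),y)$ in place of $\sigma(y)$. The points $\sigma(y_0)+(y-y_0)\sigma'(y_0)$ all have the same argument and have modulus at least $\rho$. As $nh/\rho=2\pi$, the lemma follows with $\Theta_0=n\arg\sigma(y_0)+\theta_0$.
\end{proof}

\begin{proof}[Proof of \eqref{vanish}]
Let $k$ be the integer part of $r$. If $|p-p_0|\leq(k+3)h$ and $y\in\mathcal{I}$, then $\Phi(v_p,y)=(0,2\rho)+o(\rho)$, and the chain rule gives
\[
\Theta_p=-\frac{n}{2\rho}(1+o(1))=-\frac\pi h(1+o(1)).
\]
Choose $p_1\in[p_0,p_0+2h]$ with $\Theta_0-\pi(p_1-p_0)/h\in2\pi\mathbb{Z}$. By Lemma \ref{stripe}, for $0\leq i\leq k+1$ and $y\in\mathcal{I}$ the number $\Theta(p_1+ih,y)$ lies within $Cc^2+o(1)$ of $-i\pi$ modulo $2\pi$. Fix $c$ so small that this error is less than $\pi/3$ for large $j$. Then
\[
(-1)^i\cos\Theta(p_1+ih,y)\geq\tfrac12.
\]
Consider the finite difference
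\[
E(y)=\sum_{i=0}^{k+1}(-1)^i\binom{k+1}{i}v(p_1+ih,y).
\]
When \eqref{vyy} is inserted in $E''$, the constant term cancels and the cosine terms all contribute with the same sign. Hence $E''\leq-\mu^{-2}\eps(2^k-o(1))\leq-\mu^{-2}\eps$ on $\mathcal{I}$, and
\begin{equation}\label{lower}
2E(y_0)-E(y_0+\ell)-E(y_0-\ell)\geq\mu^{-2}\eps\ell^2=\mu^{-2}c^2\rho^2n^{-r}.
\end{equation}
On the other hand,
\[
|E(y)|\leq h^k\sup_{p_1\leq p\leq p_1+kh}|\partial_p^kv(p+h,y)-\partial_p^kv(p,y)|,
\]
and $v$ is a fixed $C^r$ function. If $r=2$ the right side is $o(h^2)$. If $r>2$ it is $O(h^r)=O(\rho^rn^{-r})$. Since $\rho\to0$, in both cases $E=o(\rho^2n^{-r})$ uniformly on $\mathcal{I}$. This contradicts \eqref{lower} for large $j$.
\end{proof}

Together with \eqref{stokes}, this proves Theorem \ref{main}\,(ii).

For the counterexample in Theorem \ref{graph}, take $\zeta_j$ in \eqref{fj} to be $z$ minus the center of $D_j$. Choose $n_j\geq j+2$ so that $\|f_j\|_{C^{r-1/j}}\leq2^{-j}$, and let $K=\sum f_j$. Suppose that a $C^r$ solution of \eqref{pres} has $D^2u(P)\neq0$ at a point $P\in\mathcal{C}_i$. After a rigid motion of the plane, a change of sign, and the subtraction of an affine function, $u$ has the normalization used above, and $\det D^2u$ equals $K$ times a positive continuous function. The map $\Phi$ is now a rigid motion, so \eqref{hess} is trivial, and \eqref{vyy} holds with another positive constant in place of $\mu^{-2}$. Lemma \ref{stripe} and the proof of \eqref{vanish} apply without further change and give a contradiction. Thus $D^2u=0$ on each $\mathcal{C}_i$ in the domain of $u$, and \eqref{stokes} rules out a solution near the origin. This completes the proof of Theorem \ref{graph}.

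\renewcommand{\refname}{\centerline{\normalsize\normalfont\textsc{References}}}
\end{document}
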